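\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\N}{\mathsf{N}}
\DeclareMathOperator{\plov}{plov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
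\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Integrability and exact volume growth]{Integrability and the exact volume growth of automorphisms of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an automorphism of zero entropy of a non-uniruled complex projective variety of dimension $d$. Using the recently announced abundance and minimal model theorems, we show that an iterate of $f$ is, birationally and after a finite base change, a fiberwise unipotent affine map of an abelian scheme. On an arbitrary variety, this conclusion holds exactly when an iterate preserves a finite algebraic volume. We deduce that one partition $\lambda$ of $d$ determines the growth of all mixed degrees of $f$. In particular, the polynomial volume growth is
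\[
\plov(f)=\lambda_1^2+\cdots+\lambda_s^2.
\]
By an independent argument, valid for all projective varieties in any characteristic and for compact K\"ahler manifolds, we prove the Second Gap Principle conjectured by Hu and Jiang and find all values of $\plov$ in dimension five.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of a normal projective variety $X$ of dimension $d$, and let $H$ be an ample divisor. Gromov's approach to entropy \cite{Gromov} rests on the \emph{iterated graph} $\Gamma_n\subset X^n$, the variety of orbit segments of length $n$. For smooth complex $X$, the exponential growth rate of its volume is the topological entropy \cite{Gromov,Yomdin}. This volume and the degrees of the iterates,
\[
\Vol(\Gamma_n)=\Big(\sum_{j=0}^{n-1}(f^j)^*H\Big)^d,\qquad \deg_i(f^n)=(f^n)^*H^i\cdot H^{d-i},
\]
are both assembled from the \emph{mixed degrees}
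\[
\Phi_f(n_1,\dots,n_d)\coloneqq (f^{n_1})^*H\cdots(f^{n_d})^*H,\qquad (n_1,\dots,n_d)\in\bZ^d.
\]
We say that $f$ has \emph{zero entropy} if $f^*$ is quasi-unipotent on the N\'eron--Severi space $\N^1(X)_\bR$, or equivalently if $\deg_1(f^n)$ is polynomially bounded. Then $\deg_1(f^n)\asymp n^k$ for an even integer $k$ \cite{Keeler}. Here $\asymp$ means that the ratio of the two sides lies between two positive constants.

The ground field is $\bC$, except in Theorem~\ref{thm:gap} and its proof.

\subsection{Polynomial volume growth and degree sequences}

The \emph{polynomial volume growth} of Cantat and Paris-Romaskevich \cite{CPR} is
\[
\plov(f)\coloneqq\limsup_{n\to\infty}\frac{\log\Vol(\Gamma_n)}{\log n}.
\]
It is one less than the Gelfand--Kirillov dimension of the twisted homogeneous coordinate ring of $(X,f,H)$ \cite{Keeler,LOZ}. Its possible values were found by Artin and Van den Bergh for $d=2$ \cite{AVdB}, by Lin, Oguiso and Zhang for $d=3$ \cite{LOZ}, and by Hu and Jiang for $d=4$ \cite{HJlower}. In higher dimension, the known constraints include $\plov(f)\equiv d\pmod 2$ \cite{LOZ} and
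\[
d+\frac{k(k+2)}4\le \plov(f)\le (k/2+1)d\le d^2
\]
\cite{HJupper,HJlower}. Likewise, $\deg_i(f^n)\asymp n^{\mu_i}$, where $2\mu_i-\mu_{i-1}-\mu_{i+1}\in\{0,2,4\}$ by \cite{HJturan}; this refines the bound $k\le 2d-2$ of \cite{DLOZ}.

On abelian varieties there is an exact formula: $\plov(f)$ is the sum of the squares of the sizes of the Jordan blocks of the derivative \cite{LOZ,Hu}. Our first result says that every zero entropy automorphism of a non-uniruled variety has such a Jordan type. For a partition $\lambda=(\lambda_1\ge\dots\ge\lambda_s)$ of $d$, put
\[
S_\lambda(t_1,\dots,t_d)\coloneqq\sum_{(I_1,\dots,I_s)}\ \prod_{j=1}^s\ \prod_{\substack{a,b\in I_j\\ a<b}}\big(1+(t_a-t_b)^2\big),
\]
where the sum is over the decompositions $\{1,\dots,d\}=I_1\sqcup\dots\sqcup I_s$ with $|I_j|=\lambda_j$.

We say that $f$ \emph{preserves a finite algebraic volume} if $f^*\Omega\in\bC^*\Omega$ for some nonzero rational $m$-canonical form $\Omega$ with $\int_X|\Omega|^{2/m}<\infty$.

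\begin{theorem}\label{thm:growth}
Let $f$ be an automorphism of zero entropy of a normal complex projective variety $X$ of dimension $d$. Suppose that $X$ is not uniruled or, more generally, that an iterate of $f$ preserves a finite algebraic volume. Then there is a unique partition $\lambda$ of $d$ such that
\[
\Phi_f\asymp S_\lambda\quad\text{on }\bZ^d.
\]
Consequently:
\begin{enumerate}
\item $\plov(f)=\lambda_1^2+\dots+\lambda_s^2$;
\item $\deg_i(f^n)\asymp n^{\mu_i}$, where $\mu_i$ is the sum of the $i$ largest of the $d$ integers
\[
2(\lambda_j-1),\ 2(\lambda_j-3),\ \dots,\ -2(\lambda_j-1)\qquad(1\le j\le s).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:values}
The values of $\plov$ for zero entropy automorphisms of non-uniruled complex projective $d$-folds are exactly the numbers $\sum_j\lambda_j^2$, where $\lambda$ runs over the partitions of $d$. If $d=a(k/2+1)+b$ with $0\le b\le k/2$, the largest value for given $k$ is
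\[
a(k/2+1)^2+b^2.
\]
\end{corollary}

Adding $1$ to the numbers $\sum_j\lambda_j^2$ gives all the Gelfand--Kirillov dimensions of the corresponding rings. The second assertion settles, for non-uniruled complex varieties, the optimality problem raised in \cite[Remark~5.7]{HJupper}.

\subsection{Integrability}

Theorem~\ref{thm:growth} comes from a geometric classification.

\begin{definition}\label{def:integrable}
The automorphism $f$ is \emph{integrable} if there are
\begin{itemize}
\item an integer $\ell\ge1$ and a dominant rational map $\pi\colon X\dashrightarrow Z$, with irreducible general fiber, such that $\pi\circ f^\ell=\pi$;
\item a dominant generically finite morphism $Z'\to Z$ and an abelian scheme $\cA\to Z'$;
\item a birational map $X\times_ZZ'\dashrightarrow\cA$ over $Z'$
\end{itemize}
that conjugates $f^\ell$ to $x\mapsto Ux+\tau$, where $U$ is a unipotent automorphism of the group scheme $\cA$ and $\tau$ is a section. The base or the fibers may be points.
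\end{definition}

\begin{theorem}\label{thm:structure}
An automorphism of zero entropy of a normal complex projective variety $X$ is integrable if and only if one of its iterates preserves a finite algebraic volume. This is always the case when $X$ is not uniruled.
\end{theorem}

The prototype is the theorem of Gizatullin \cite{Giz} on the genus one fibrations of parabolic surface automorphisms. For parabolic automorphisms of hyperk\"ahler manifolds with an invariant Lagrangian fibration, see Amerik and Cantat \cite{AC}.

\begin{remark}
Theorems~\ref{thm:growth} and~\ref{thm:structure} and Corollary~\ref{cor:values} depend on the main results of three recent preprints \cite{OAIa,OAIb,OAIc}, on abundance, minimal models and generalized abundance. We state what we need in Theorem~\ref{thm:mmp} and use it as a black box. The growth formula for integrable maps (Theorem~\ref{thm:affine}) and Theorem~\ref{thm:gap} do not depend on these preprints.
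\end{remark}

\begin{remark}
Here is the idea of the proofs. On a generic level set of the invariant functions, the invariant volume defines a Calabi--Yau pair. After an \'etale cover, this pair is a product $W\times A$ with $A$ abelian and $H^1(W,\mathcal O_W)=0$. If $W$ were not a point, the leading coefficient of $n\mapsto(f^n)^*H$ along $W$ would give an invariant linear system, and hence a new invariant function. Abundance type statements were used in a similar spirit by Oguiso and Zhang \cite{OZ} for wild automorphisms.

On an abelian scheme, the derivative of $x\mapsto Ux+\tau$ in Betti coordinates is a unipotent matrix which is constant along orbits. Its generic Jordan type is $\lambda$. Betti coordinates were applied to fiberwise translations in \cite{FT,AC}.
\end{remark}

\subsection{The Second Gap Principle}

We do not know whether Theorem~\ref{thm:growth} holds for all uniruled varieties, or in positive characteristic. Two of its consequences can nevertheless be proved in full generality.

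\begin{theorem}\label{thm:gap}
Let $X$ be a normal projective variety over an algebraically closed field of any characteristic, or a compact K\"ahler manifold, of dimension $d\ge2$. Let $f$ be an automorphism of zero entropy.
\begin{enumerate}
\item Either $\plov(f)=d^2$ or $\plov(f)\le(d-1)^2+1$.
\item If $d=5$, then $\plov(f)\in\{5,7,9,11,13,17,25\}$.
\end{enumerate}
\end{theorem}

Both assertions are sharp, by Example~\ref{ex:tori}. The first is \cite[Conjecture~1.9]{HJlower}. Hu and Jiang obtained the bound $d(d-2)+2\lfloor d/4\rfloor$ for $d\ge4$, which gives the conjecture up to dimension $7$.

\smallskip

Section~\ref{sec:prel} collects facts on mixed degrees, invariant volumes and minimal models. Theorem~\ref{thm:structure} is proved in \S\ref{sec:structure}, and Theorem~\ref{thm:growth} and Corollary~\ref{cor:values} in \S\ref{sec:growth}. Section~\ref{sec:gap} contains the proof of Theorem~\ref{thm:gap}, followed by examples and a question.

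\section{Preliminaries}\label{sec:prel}

We follow \cite{KM} for singularities of pairs and write $q(X)=h^1(X,\mathcal O_X)$. A \emph{first integral} of a birational map is a nonconstant rational function fixed by some iterate.

\subsection{Mixed degrees of birational maps}

Let $g$ be a birational self-map of a projective $d$-fold $Y$ with a nef and big divisor $H_Y$. We define $\Phi_g(n_1,\dots,n_d)$ by intersecting the pullbacks of $H_Y$ on a model on which all the $g^{n_i}$ become morphisms to $Y$.

\begin{lemma}\label{lem:invariance}
Let $f$ be an automorphism of $X$.
\begin{enumerate}
\item If $\varphi\colon Y\dashrightarrow X$ is dominant and generically finite and $\varphi\circ g=f\circ\varphi$, then $\Phi_g\asymp\Phi_f$.
\item For $\ell\ge1$, we have $\Phi_f(n_1,\dots,n_d)\asymp\Phi_{f^\ell}(\lfloor n_1/\ell\rfloor,\dots,\lfloor n_d/\ell\rfloor)$.
\end{enumerate}
\end{lemma}

\begin{proof}
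(1) Passing to a higher model, we may assume that $\varphi$ is a morphism. For large $C$, both $CH_Y-\varphi^*H$ and $C\varphi^*H-H_Y$ are $\bQ$-linearly equivalent to effective divisors. This persists under dominant pullback, and effective divisors meet products of nef divisors nonnegatively. So we can compare the two products one factor at a time.

(2) For large $C$, both $CH-(f^j)^*H$ and $C(f^j)^*H-H$ are ample for $0\le j<\ell$.
\end{proof}

In particular, zero entropy is inherited by equivariant generically finite covers.

\subsection{Finite algebraic volumes}

A nonzero rational $m$-canonical form $\Omega$ has an order $\ord_E\Omega$ along every prime divisor $E$ over $X$. We say that $\Omega$ has \emph{finite volume} if $\ord_E\Omega>-m$ for all such $E$. It is enough to test the divisors of one smooth projective model on which $\dv\Omega$ has simple normal crossing support, and the condition is equivalent to $\int|\Omega|^{2/m}<\infty$. The first description makes sense over any field of characteristic zero. The second shows that the condition is stable under generically finite pullback.

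The first part of the next lemma is a known variant of the finiteness of pluricanonical representations; cf.\ \cite[\S3]{FG}.

\begin{lemma}\label{lem:finite}
Let $f$ be a birational self-map of $X$.
\begin{enumerate}
\item Let $R$ be a finite-dimensional $f^*$-stable space of rational $m$-canonical forms whose nonzero elements have finite volume. Then $f^*|_R$ has finite order.
\item Suppose that $f$ preserves a finite algebraic volume and has no first integral. Then every finite-dimensional $f^*$-stable subspace of $\bC(X)$ consists of constants.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\Theta\mapsto(\int|\Theta|^{2/m})^{m/2}$ on $R$ is continuous, homogeneous, positive away from $0$ and $f^*$-invariant. So $f^*|_R$ generates a bounded group and is diagonalizable.

Let $f^*\Theta=c\Theta$ with $\Theta\ne0$. Write $\Theta=\phi\,\theta^{\otimes m}$ with $\theta$ a rational top form, and put $\omega=\phi^{1/m}\theta$. Any extension of $f^*$ to $\overline{\bC(X)}$ multiplies $\omega$ by an $m$-th root $c'$ of $c$. It therefore preserves the field $\bC(X)(\phi^{1/m})$. On a smooth projective model of this field, $\omega$ is square integrable, hence holomorphic. Birational maps act on holomorphic top forms through a finite group \cite[Theorem~14.10]{Ueno}. So $c'$ and $c$ are roots of unity.

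(2) Let $\Omega$ be the given form and $F$ the subspace. For large $r$, all nonzero elements of $F\cdot\Omega^{\otimes r}$ have finite volume. Applying (1) to this space and to $\bC\Omega$, we see that $f^*|_F$ has finite order.
\end{proof}

\subsection{Minimal models and Calabi--Yau pairs}

By a \emph{Calabi--Yau pair} we mean a projective klt pair $(V,\Delta)$, with $\Delta$ an effective $\bQ$-divisor, such that $K_V+\Delta\sim_\bQ0$.

\begin{theorem}\label{thm:mmp}
The following hold over $\bC$.
\begin{enumerate}
\item \emph{(\cite{OAIa})} A smooth projective variety with pseudo-effective canonical class has nonnegative Kodaira dimension. If $(V,\Delta)$ is a projective klt $\bQ$-pair and $K_V+\Delta$ is nef, then $K_V+\Delta$ is semiample.
\item \emph{(\cite{OAIb})} A projective generalized klt $\bQ$-pair with pseudo-effective adjoint divisor has a minimal model. This includes ordinary klt pairs.
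\item \emph{(\cite{OAIc})} A nef $\bQ$-Cartier divisor on a Calabi--Yau pair is numerically equivalent to a semiample one.
\end{enumerate}
\end{theorem}

Assertion (3) is a case of the generalized abundance conjecture of Lazi\'c and Peternell \cite{LP}. We also use a theorem of Ambro.

\begin{theorem}[{\cite[Theorem~0.1]{Ambro}}]\label{thm:ambro}
The Albanese map of a Calabi--Yau pair $(V,\Delta)$ is a surjective morphism with connected fibers. There are a finite \'etale cover $A\to\Alb(V)$ and a pair $(W,\Delta_W)$ such that $(V,\Delta)\times_{\Alb(V)}A\simeq(W,\Delta_W)\times A$ over $A$.
\end{theorem}

\begin{lemma}\label{lem:sections}
Let $(W,\Delta)$ be a $\bQ$-factorial Calabi--Yau pair with $q(W)=0$. Let $\nu\colon\widetilde W\to W$ be a resolution and $M\not\equiv0$ a nef $\bQ$-divisor on $\widetilde W$. Then $\kappa(W,\nu_*M)\ge1$.
\end{lemma}

\begin{proof}
Put $M_W=\nu_*M$. For small rational $\epsilon>0$, the generalized pair with boundary $\Delta$ and nef part $\epsilon M$ is generalized klt. Its adjoint divisor is $\bQ$-linearly equivalent to $\epsilon M_W$, which is pseudo-effective. Let $W\dashrightarrow W'$ be a minimal model, and let $\Delta'$ and $M_{W'}$ be the pushforwards. Then $(W',\Delta')$ is a Calabi--Yau pair, $M_{W'}$ is nef, and $\kappa(W',M_{W'})=\kappa(W,M_W)$.

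On a common resolution, the negativity lemma shows that the pullback of $M_{W'}$ is the pullback of $M$ plus an effective divisor. Hence $M_{W'}\not\equiv0$. As klt singularities are rational, $q(W')=0$, so numerical and $\bQ$-linear equivalence agree on $W'$. By Theorem~\ref{thm:mmp}(3), $M_{W'}$ is semiample, and thus $\kappa(W',M_{W'})\ge1$.
\end{proof}

\section{Integrability of automorphisms of zero entropy}\label{sec:structure}

\subsection{Automorphisms without first integrals}

The core of Theorem~\ref{thm:structure} is the following statement.

\begin{theorem}\label{thm:abelian}
Let $f$ be an automorphism of zero entropy of a smooth projective variety $X$. Suppose that $f$ preserves a finite algebraic volume and has no first integral. Then $X$ is birational to an abelian variety, on which an iterate of $f$ acts as $x\mapsto Ux+\tau$ with $U$ unipotent.
\end{theorem}

Let $\Omega$ be an $m$-canonical form of finite volume with $f^*\Omega\in\bC^*\Omega$. The function $E\mapsto\ord_E\Omega$ on prime divisors over $X$ is $f$-invariant.

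\begin{lemma}\label{lem:model}
Under the hypotheses of Theorem~\ref{thm:abelian}, there is a normal projective model $V$ of $X$ on which $\Delta\coloneqq-\frac1m\dv_V\Omega$ is effective. Then $(V,\Delta)$ is a Calabi--Yau pair, and the discrepancy of a prime divisor $E$ over $V$ is $\frac1m\ord_E\Omega$.
\end{lemma}

\begin{proof}
By \cite[Proposition~2.36]{KM}, there is a smooth projective model $Y$ on which the components of the polar divisor of $\Omega$ are smooth and disjoint. Write this polar divisor as $m\Delta_Y$. The coefficients of $\Delta_Y$ are less than $1$, so every exceptional divisor over $Y$ has positive discrepancy for $(Y,\Delta_Y)$. It follows that $R_r\coloneqq H^0(Y,rm(K_Y+\Delta_Y))$ is the space of rational $rm$-canonical forms $\Theta$ such that
\[
\ord_E\Theta\ge r\min(0,\ord_E\Omega)\quad\text{for every prime divisor $E$ over }X.
\]
Hence $R_r$ is $f^*$-stable, contains $\Omega^{\otimes r}$, and its nonzero elements have finite volume. By Lemma~\ref{lem:finite}(1), an iterate of $f$ fixes $\Theta/\Omega^{\otimes r}$ for every $\Theta\in R_r$. So $\dim R_r=1$ for all $r$, and $\kappa(K_Y+\Delta_Y)=0$.

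By Theorem~\ref{thm:mmp}(1),(2), the pair $(Y,\Delta_Y)$ has a minimal model $(V,\Delta)$ with $K_V+\Delta\sim_\bQ0$. The divisor $\dv_V\Omega+m\Delta$ is effective and $\bQ$-linearly trivial, hence zero. The formula for the discrepancies follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
\emph{Step 1: a product model.} Since $\pi_1(X)$ is finitely generated, some iterate of $f$ lifts to any given connected finite \'etale cover. The lift again satisfies the hypotheses. Indeed, the minimal polynomial over $\bC(X)$ of a first integral of the lift would have constant coefficients.

By Lemma~\ref{lem:model} and Theorem~\ref{thm:ambro}, each such cover has a surjective Albanese map, so its irregularity is at most $\dim X$. Choose a cover of maximal irregularity, and pull it back by the \'etale cover of its Albanese variety given by Theorem~\ref{thm:ambro}. We obtain a connected finite \'etale cover $X'$ of $X$ with a model
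\[
(V,\Delta)=(W,\Delta_W)\times A
\]
as in Lemma~\ref{lem:model}. Maximality gives $q(W)=0$, so $A=\Alb(X')$. We replace the Calabi--Yau pair $(W,\Delta_W)$ by a crepant $\bQ$-factorial terminal model \cite[Corollary~1.4.3]{BCHM}. Let $f'$ be a lift to $X'$ of an iterate of $f$, chosen to act unipotently on $\N^1(X')_\bR$.

The pair $(V,\Delta)$ is now terminal. So the prime divisors on $V$ are exactly the prime divisors $E$ over $X'$ with $\ord_E\Omega\le0$. This set is $f'$-invariant, and therefore $f'$ acts on $V$ as an isomorphism in codimension one. It induces an automorphism $f'^*$ of
\[
\Cl(V)=\Cl(W)\oplus\Pic(A)
\]
which preserves $h^0$; the decomposition holds because $q(W)=0$. As $f'$ descends to $A$, the subgroup $\Pic(A)$ is preserved. Let $\sigma$ be the induced automorphism of the quotient $\Cl(W)$.

\smallskip

\emph{Step 2: an invariant class on $W$.} Suppose that $\dim W>0$. Let $\mu\colon\widetilde X\to X'$ and $\nu\colon\widetilde X\to V$ be a common resolution. For a divisor $D$ on $X'$, let $\rho(D)$ be the image of $\nu_*\mu^*D$ in $\Cl(W)_\bQ=\N^1(W)_\bQ$. Since $\Pic^0(X')$ comes from $A$, this defines a linear map $\rho$ on $\N^1(X')_\bQ$. The coefficient of a prime divisor $E\subset V$ in $\nu_*\mu^*D$ is $\ord_ED$, and $f'$ permutes these divisors. Hence
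\begin{equation}\label{eq:equivariance}
\rho\circ f'^*=\sigma\circ\rho.
\end{equation}
For general $a\in A$, the map $\nu_a\colon\widetilde X_a\to W$ is a resolution and $\rho(D)=\nu_{a*}(\mu^*D|_{\widetilde X_a})$. One choice of $a$ works for all $D$, since it is enough to treat a basis of $\N^1(X')_\bQ$.

Let $H'$ be ample on $X'$. The map
\[
n\longmapsto\mu^*(f'^n)^*H'|_{\widetilde X_a}\in\N^1(\widetilde X_a)_\bQ
\]
is a polynomial with nonzero nef values. Its leading coefficient $M$ is therefore rational, nef and nonzero. By Lemma~\ref{lem:sections}, $M_W\coloneqq\nu_{a*}M$ has Iitaka dimension at least $1$. In particular $M_W\ne0$, so it is the leading coefficient of the polynomial $P(n)\coloneqq\rho((f'^n)^*H')$. By \eqref{eq:equivariance} we have $\sigma P(n)=P(n+1)$, and so $\sigma M_W=M_W$.

\smallskip

\emph{Step 3: $W$ is a point.} A sufficiently divisible multiple $D$ of $M_W$ is Cartier, has $h^0(W,D)\ge2$, and satisfies $\sigma D=D$ in $\Cl(W)$. Thus $f'^*D=D+N$ in $\Cl(V)$ for some $N\in\Pic(A)$. The K\"unneth formula gives
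\[
h^0(W,rD)=h^0(W,rD)\,h^0(A,rN)\qquad(r\ge1).
\]
So $h^0(A,rN)=1$ for all $r\ge1$. Twice an effective divisor on an abelian variety is base point free, and hence $N=0$.

Consequently $f'$ acts linearly on $H^0(V,D)$, once we choose an isomorphism $f'^*\mathcal O(D)\simeq\mathcal O(D)$. Let $s_0$ be an eigenvector. Then $\{s/s_0:s\in H^0(V,D)\}$ is an $f'^*$-stable subspace of $\bC(X')$ of finite dimension at least $2$. This contradicts Lemma~\ref{lem:finite}(2). So $W$ is a point, and $X'$ is birational to an abelian variety.

\smallskip

\emph{Step 4: descent to $X$.} Connected finite \'etale covers of $X'$ are also birational to abelian varieties. So we may assume that $X'\to X$ is Galois, with group $G$, and that $X'\to A\coloneqq\Alb(X')$ is birational. The lift $f'$ normalizes $G$ and acts on $A$ as $g(x)=Ux+\tau$. We have $\deg_1(g^n)\asymp\|U^n\|^2$, with the norm taken on $\Lie A$. By Lemma~\ref{lem:invariance} and Kronecker's theorem, $U$ is quasi-unipotent. After passing to an iterate, $U$ is unipotent and $g$ commutes with $G$.

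On $B\coloneqq A/(U-1)A$, the map $g$ is the translation by the image $\bar\tau$ of $\tau$. Since there is no first integral, $\bZ\bar\tau$ is Zariski dense in $B$. Let $x\mapsto Tx+c$ be an element of $G$. Commutation with $g$ means that
\[
TU=UT,\qquad (T-1)\tau=(U-1)c.
\]
So $T$ acts on $B$ and fixes $\bar\tau$, and therefore acts trivially on $B$. On $\Lie A$, this says that $\im(T-1)\subset\im(U-1)$. As $T$ has finite order, $\Lie A=\ker(T-1)\oplus\im(T-1)$, and both summands are $U$-stable. Thus the nilpotent operator $U-1$ is surjective on $\im(T-1)$, which forces $T=1$.

Hence $G$ acts by translations, and $X$ is birational to the abelian variety $A/G$. The map induced by $g$ has the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

\begin{proof}
By equivariant resolution, we may assume that $X$ is smooth. If $X$ is not uniruled, then $K_X$ is pseudo-effective \cite{BDPP}. By Theorem~\ref{thm:mmp}(1), $H^0(X,mK_X)\ne0$ for some $m\ge1$, and any eigenvector of $f^*$ in this space has finite volume. It remains to prove the equivalence.

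Suppose that an iterate of $f$ preserves the line spanned by an $m$-canonical form $\Omega$ of finite volume. Let $K_0\subset\bC(X)$ be the field of functions fixed by some iterate. It is algebraically closed in $\bC(X)$, since an iterate that fixes the coefficients of a polynomial permutes its roots. It is also finitely generated. Replacing $f$ by an iterate, we may assume that $f$ fixes $K_0$ pointwise and preserves $\bC\Omega$. Let $Z$ be a projective model of $K_0$. Replacing $X$ by an equivariant resolution of the graph of $X\dashrightarrow Z$, we get a morphism $\pi\colon X\to Z$ with $\pi\circ f=\pi$.

Let $\bk$ be an algebraic closure of $K_0$. The geometric generic fiber $X_\bk$ is a smooth projective variety on which $f$ acts. We check the hypotheses of Theorem~\ref{thm:abelian} for it.
\begin{itemize}
\item The first degrees of the iterates on $X_\bk$ are values of a fixed linear form on the classes $(f^n)^*H$. So they are polynomially bounded.
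\item The fixed field of any iterate on $\bk(X_\bk)=\bC(X)\otimes_{K_0}\bk$ is $K_0\otimes_{K_0}\bk=\bk$.
\item Dividing $\Omega$ by the $m$-th power of a rational top form on $Z$ gives an eigenform on $X_\bk$. On a resolution where $\dv\Omega$ has simple normal crossing support, the divisor of this form is the restriction of $\dv\Omega$ to the generic fiber. So it has finite volume.
\end{itemize}
These conditions are algebraic, and $\bk$ is isomorphic to $\bC$ as an abstract field. Hence Theorem~\ref{thm:abelian} applies to $X_\bk$. The abelian variety, the birational map, $U$ and $\tau$ are defined over a finite extension of $K_0$. Spreading them out shows that $f$ is integrable.

Conversely, let $f$ be integrable, with notation as in Definition~\ref{def:integrable}. Extend $\cA\to Z'$ birationally to a morphism $p\colon\overline\cA\to\overline Z$ of smooth projective varieties. Let $\omega$ be the product of a translation invariant top form on the generic fiber and a rational top form on $\overline Z$. It is invariant under $x\mapsto Ux+\tau$, and $2\dv\omega\ge-p^*B$ for some effective divisor $B$ on $\overline Z$.

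If $\overline Z$ is a point, put $\phi=1$. Otherwise choose $\phi\in\bC(\overline Z)^*$ with $\dv\phi\ge B-B'$, where $B'$ is a general member of a sufficiently ample linear system. Then $p^*B'$ is smooth, and the invariant $2$-canonical form $\phi\,\omega^{\otimes2}$ has at most a simple pole along it and no other poles. In both cases this form has finite volume. Its norm under $\overline\cA\dashrightarrow X$ is an $f^\ell$-invariant pluricanonical form on $X$. The norm has finite volume by the inequality between geometric and arithmetic means.
\end{proof}

\section{Mixed degrees of affine maps of abelian schemes}\label{sec:growth}

The aim of this section is the following formula.

\begin{theorem}\label{thm:affine}
Let $\cA\to Z$ be an abelian scheme over a complex variety, with $\dim\cA=d$, and let $g(x)=Ux+\tau$ with $U$ unipotent. Regard $g$ as a birational self-map of a projective model of $\cA$. Then $\Phi_g\asymp S_\lambda$ for a partition $\lambda$ of $d$.
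\end{theorem}

\subsection{Mixed discriminants of a unipotent orbit}

We identify Hermitian forms on $\bC^d$ with real $(1,1)$-forms. For a unipotent matrix $G$ and real $t$, put $G^t=\exp(t\log G)$.

\begin{lemma}\label{lem:linear}
Let $G$ be unipotent of Jordan type $\lambda$, and let $h$ be a positive definite Hermitian form on $\bC^d$. Then the polynomial
\[
D(t)\coloneqq\frac{(G^{t_1})^*h\wedge\dots\wedge(G^{t_d})^*h}{h^d}
\]
satisfies $D\asymp S_\lambda$ on $\bR^d$.
\end{lemma}

\begin{proof}
Any two positive definite forms are comparable, so we are free to choose $h$. Identify $\bC^d$ with the space of tuples $(p_1,\dots,p_s)$ of polynomials with $\deg p_j<\lambda_j$, and $G$ with the shift $p_j(x)\mapsto p_j(x+1)$. Take $h=\sum_j\int_0^1|p_j(u)|^2du$, so that
\[
(G^t)^*h=\sum_j\int_0^1|p_j(t+u)|^2du.
\]
The wedge product of $d$ rank one forms $|l_1|^2,\dots,|l_d|^2$ is a fixed positive multiple of $|\det(l_1,\dots,l_d)|^2\,h^d$. For the evaluation functionals above, the determinant vanishes unless exactly $\lambda_j$ of them involve $p_j$, for every $j$. In that case it is a product of Vandermonde determinants. So for some $c>0$,
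\[
D(t)=c\sum_{(I_1,\dots,I_s)}\int_{[0,1]^d}\ \prod_j\prod_{\substack{a,b\in I_j\\a<b}}(t_a-t_b+u_a-u_b)^2\,du.
\]
For a fixed number of polynomials in $u$ of bounded degree, the $L^2$ norm of the product is comparable to the product of the norms, by compactness of the unit spheres. The squared norm of $t_a-t_b+u_a-u_b$ is $(t_a-t_b)^2+1/6$. The lemma follows.
\end{proof}

\subsection{Comparison with the Betti form}

By Lemma~\ref{lem:invariance}, whose proof of (1) applies equally to birational maps, we may shrink $Z$ and choose the projective model. So let $Z$ be a smooth closed subvariety of $\bC^r$. Let $L$ be a symmetric line bundle on $\cA$, rigidified along the zero section, with sections $s_0,\dots,s_N$ that define a closed embedding $\cA\subset\bP^N\times Z$.

We recall the Betti form; see \cite{Mok}, \cite[\S2]{CGHX} and \cite[\S2]{DGH}. Let $e$ be the relative dimension. Over a small ball in $Z$, there is a real analytic map $b$ from $\cA$ to $(\bR/\bZ)^{2e}$ which is a group isomorphism on each fiber and whose level sets are complex submanifolds. The bundle $L$ has a smooth Hermitian metric for which $[2]^*L\simeq L^{\otimes4}$ is an isometry. Its curvature form $\beta$ is locally the pullback by $b$ of a constant form. It is semipositive, and positive on the fibers.

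Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, let $z$ be the coordinate on $\bC^r$, and put
\[
\psi=\log(1+|z|^2),\qquad\alpha=dd^c\psi,\qquad\theta=\omega_{\mathrm{FS}}+\alpha,\qquad\eta=\beta+\alpha,
\]
where $\omega_{\mathrm{FS}}$ is the Fubini--Study form of $\bP^N$. For the closure of $\cA$ in $\bP^N\times\bP^r$, polarized by $\mathcal O(1,1)$, we have
\[
\Phi_g(n_1,\dots,n_d)=\int_\cA(g^{n_1})^*\theta\wedge\dots\wedge(g^{n_d})^*\theta.
\]
We want to replace $\theta$ by $\eta$. Integral formulas of this kind appear in \cite{GV}; the comparison that we need has a short direct proof.

\begin{proposition}\label{prop:betti}
On $\bZ^d$ we have
\[
\Phi_g(n_1,\dots,n_d)\asymp\int_\cA(g^{n_1})^*\eta\wedge\dots\wedge(g^{n_d})^*\eta.
\]
\end{proposition}

\begin{proof}
We have $\theta-\eta=dd^cu$ with $u=\log\sum_i\|s_i\|^2$. Put
\[
v\coloneqq4u-u\circ[2]=\log\frac{(\sum_i\|s_i\|^2)^4}{\sum_i\|[2]^*s_i\|^2}.
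\]
The metric cancels in this quotient, which is therefore a positive continuous semialgebraic function on $\cA$. Its maximum and minimum on the compact set $\{|z|\le R\}$ are semialgebraic functions of $R$. Hence $|v|\le C_0(1+\psi)$ for some $C_0$. On each fiber we have $4\sup|u|\le\sup|u|+\sup|v|$, so also $|u|\le C_0(1+\psi)$. For $C>C_0$, both functions $C\psi\pm u$ are thus \emph{exhaustions}, that is, their sublevel sets are compact.

We use a standard comparison of masses. Let $\xi$ and $\xi'=\xi+dd^c\phi$ be smooth closed semipositive $(1,1)$-forms on $\cA$, with $\phi$ a smooth exhaustion. Let $T$ be a product of $d-1$ smooth closed semipositive $(1,1)$-forms. Then
\begin{equation}\label{eq:mass}
\int_\cA T\wedge\xi\le\int_\cA T\wedge\xi'.
\end{equation}
To see this, take a smooth convex function $\chi$ that is constant on $(-\infty,R]$ and is the identity on $[R+2,\infty)$. The form
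\[
\xi_R\coloneqq\xi+dd^c\chi(\phi)=(1-\chi'(\phi))\xi+\chi'(\phi)\xi'+\chi''(\phi)\,d\phi\wedge d^c\phi
\]
is semipositive and equals $\xi$ on $\{\phi<R\}$. It differs from $\xi'$ by $dd^c$ of a compactly supported function. By Stokes' theorem, $\int_{\{\phi<R\}}T\wedge\xi\le\int_\cA T\wedge\xi'$. Now let $R\to\infty$.

Since $g$ is an automorphism of $\cA$ over $Z$, the functions $(C\psi\pm u)\circ g^n$ are exhaustions. Applying \eqref{eq:mass} to them, and using $\alpha\le\theta$ and $\alpha\le\eta$, we get
\begin{align*}
\int T\wedge(g^n)^*\eta&\le\int T\wedge(g^n)^*(\theta+C\alpha)\le(1+C)\int T\wedge(g^n)^*\theta,\\
\int T\wedge(g^n)^*\theta&\le\int T\wedge(g^n)^*(\eta+C\alpha)\le(1+C)\int T\wedge(g^n)^*\eta.
\end{align*}
Replacing the factors one at a time gives the result, with constant $(1+C)^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
The level sets of $b$ give a complex linear splitting
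\[
T_x\cA=\Lie\cA_z\oplus T_zZ\qquad(x\in\cA_z).
\]
In this splitting, $\eta$ is a positive definite Hermitian form $h_z$ that depends only on $z$. In the coordinates $(b,z)$, the map $g$ reads $(b,z)\mapsto(Ub+b(\tau(z)),z)$, where $U$ is a constant integral matrix. So the derivative of $g$ at $x$ also depends only on $z$. It is the unipotent matrix
\[
G_z=\begin{pmatrix}U|_{\Lie\cA_z}&\delta_z\\0&1\end{pmatrix},
\]
where $\delta_z$ is the vertical component of the derivative of $\tau$ at $z$. Since $g$ preserves each fiber, the derivative of $g^n$ is $G_z^n$. Let $D_z$ be the polynomial attached to $(G_z,h_z)$ in Lemma~\ref{lem:linear}. Proposition~\ref{prop:betti} becomes
\[
\Phi_g(n)\asymp P(n)\coloneqq\int_\cA D_z(n)\,\eta^d\qquad(n\in\bZ^d).
\]
The matrix $G_z$ is real analytic in $z$, and $Z$ is connected. So $G_z$ has a constant Jordan type $\lambda$ outside a set of measure zero. By Lemma~\ref{lem:linear}, $D_z\asymp S_\lambda$ for almost all $z$, with constants depending on $z$.

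For some $c>0$, the closed set $\{z:D_z\ge cS_\lambda\text{ on }\bR^d\}$ has positive measure. This bounds $P$ from below by a positive multiple of $S_\lambda$.

For the upper bound, note that every $D_z$ lies in the space $\mathcal P$ of polynomials of degree at most $2d-2$ in each variable. Its coefficients are fixed linear combinations of its values at integer points, so they are integrable against $\eta^d$. The elements of $\mathcal P$ that are $O(S_\lambda)$ on $\bR^d$ form a linear subspace. This subspace contains $D_z$ for almost all $z$, and hence contains $P$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:growth} and Corollary~\ref{cor:values}}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By Theorem~\ref{thm:structure}, a generically finite map $\cA\dashrightarrow X$ semiconjugates a map $g$ as in Theorem~\ref{thm:affine} to some $f^\ell$. Replacing each $n_i$ by $\lfloor n_i/\ell\rfloor$ changes $S_\lambda$ by a bounded factor. So Lemma~\ref{lem:invariance} gives $\Phi_f\asymp S_\lambda$.

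The polynomial $S_\lambda$ has degree $\sum_j\lambda_j(\lambda_j-1)$, and its leading homogeneous part is nonnegative. Summing over $\{0,\dots,n-1\}^d$ gives $\Vol(\Gamma_n)\asymp n^{\sum_j\lambda_j^2}$, which proves (1).

Evaluating $S_\lambda$ at $(n,\dots,n,0,\dots,0)$, with $i$ entries equal to $n$, gives
\[
\mu_i=\max\Big\{\sum_j2i_j(\lambda_j-i_j)\ :\ 0\le i_j\le\lambda_j,\ \sum_ji_j=i\Big\}.
\]
The number $2i_j(\lambda_j-i_j)$ is the sum of the first $i_j$ terms of the decreasing sequence $2(\lambda_j-1),2(\lambda_j-3),\dots$, and (2) follows. The differences $\mu_i-\mu_{i-1}$ recover the multiset in (2). One reads off $\lambda$ from it by repeatedly removing the string that starts at its largest element. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
Every partition occurs, by Example~\ref{ex:tori}. We have $k=\mu_1=2(\lambda_1-1)$. By convexity, $\sum_j\lambda_j^2$ is largest for given $\lambda_1$ when as many parts as possible equal $\lambda_1$.
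\end{proof}

\section{The Second Gap Principle in arbitrary characteristic}\label{sec:gap}

\subsection{Partial degrees of the leading form}

Let $X$ and $f$ be as in Theorem~\ref{thm:gap}. In the K\"ahler case, $H$ is a K\"ahler class and $H^{1,1}(X,\bR)$ replaces $\N^1(X)_\bR$. Passing to an iterate does not change $\plov$, so we assume that $f^*$ is unipotent. Then $\Phi_f$ is a polynomial, called the dynamical intersection polynomial in \cite{HJlower}.

Let $w$ be its degree and $Q$ its homogeneous part of degree $w$. Then $Q$ is symmetric and invariant under simultaneous translation of its variables. Since $Q(t)=\lim_{n\to\infty} n^{-w}\Phi_f(nt)$, it is nonnegative on $\bR^d$. A Riemann sum gives $\Vol(\Gamma_n)\sim n^{d+w}\int_{[0,1]^d}Q$. So, as observed in \cite{HJlower},
\[
\plov(f)=d+w,\qquad w\text{ even}.
\]

Fix $d-2$ arguments of $Q$, and write $B(x,y)$ for the resulting function of the other two. Then
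\begin{equation}\label{eq:hodge}
\text{every matrix $(B(x_i,x_j))_{i,j}$ has at most one positive eigenvalue.}
\end{equation}
Indeed, the same statement holds for $\Phi_f$ at integer points by the mixed Hodge index theorem (see \cite{DN} in the K\"ahler case). It passes to $Q$ by scaling and continuity. Together with $B\ge0$, it implies the Ptolemy inequality \cite[Theorem~2.10(2)]{HJturan}:
\begin{equation}\label{eq:ptolemy}
\Big|\sqrt{B(x,y)B(x',y')}-\sqrt{B(x,y')B(x',y)}\Big|\le\sqrt{B(x,x')B(y,y')}.
\end{equation}

Hu and Jiang used the Ptolemy inequality to bound the second differences of the exponents $\mu_i$. We apply it to a different sequence. Let $D_p$ be the total degree of $Q$ in its first $p$ variables, so that $0=D_0\le D_1\le\dots\le D_d=w$.

\begin{lemma}\label{lem:partial}
For $1\le p\le d-1$, we have $2D_p-D_{p-1}-D_{p+1}\le2$.
\end{lemma}

\begin{proof}
Suppose that $\delta\coloneqq2D_p-D_{p-1}-D_{p+1}>2$. Write $t=(y,z)\in\bR^p\times\bR^{d-p}$ and $Q=Q_0+Q_1+\cdots$, where $Q_i$ is bihomogeneous of bidegree $(D_p-i,\,w-D_p+i)$. The polynomial $Q_0$ is nonzero and nonnegative. Fix an open box on which $Q_0>0$, and put $R=Q_1/Q_0$. On this box, as $n\to\infty$,
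\begin{equation}\label{eq:expansion}
\log Q(ny,z)=D_p\log n+\log Q_0(y,z)+\frac{R(y,z)}n+O(n^{-2}).
\end{equation}

Take points $(y,z)$ and $(y',z')$ of the box such that $y,y'$ differ in only one coordinate, and likewise $z,z'$. Apply \eqref{eq:ptolemy} to these two coordinates, after multiplying $y$ and $y'$ by $n$. On the right we get two values of $Q$, in which all arguments are bounded except for $p+1$, respectively $p-1$, of size $O(n)$. So the right side is $O(n^{(D_{p+1}+D_{p-1})/2})$. Each square root on the left is comparable to $n^{D_p}$. Hence
\[
\frac{Q(ny,z)\,Q(ny',z')}{Q(ny,z')\,Q(ny',z)}=1+O(n^{-\delta/2})=1+o(1/n).
\]
By \eqref{eq:expansion}, $R(y,z)+R(y',z')-R(y,z')-R(y',z)=0$. Thus $\partial_{y_i}\partial_{z_j}R=0$ for all $i,j$. But $R$ has bidegree $(-1,1)$, so Euler's identity gives $\sum_{i,j}y_iz_j\partial_{y_i}\partial_{z_j}R=-R$. Therefore $Q_1=0$.

Translation invariance says that $(\sum_i\partial_{y_i}+\sum_j\partial_{z_j})Q=0$. Its part of degree $D_p-1$ in $y$ now reads $\sum_i\partial_{y_i}Q_0=0$. So $Q_0$ is invariant under simultaneous translation of $y_1,\dots,y_p$, and it stays nonzero when we set $y_p=0$. This gives $D_{p-1}=D_p$. Then $\delta=D_p-D_{p+1}\le0$, a contradiction.
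\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

\begin{proof}
Put $e_p=D_p-D_{p-1}\ge0$. Then $w=\sum_pe_p$, and $e_p\le e_{p+1}+2$ by Lemma~\ref{lem:partial}. Translation invariance shows that $Q$ stays nonzero when $t_d=0$, so $e_d=0$. In particular $w\le d(d-1)$.

(1) Suppose that $Q$ stays nonzero when $t_{d-1}=t_d=0$. Then $D_{d-2}=w$, so $e_{d-1}=0$ and
\[
w\le2+4+\dots+2(d-2)=(d-1)(d-2).
\]
This means that $\plov(f)\le(d-1)^2+1$. Otherwise, by symmetry and translation invariance, $Q$ vanishes on every hyperplane $t_a=t_b$. Being nonnegative, it is divisible by $\prod_{a<b}(t_a-t_b)^2$. Then $w=d(d-1)$ and $\plov(f)=d^2$.

(2) By (1) and the evenness of $w$, we only have to exclude $w=10$. Assume that $w=10$. The degree $D_1$ is even because $Q\ge0$, and $D_1\ge6$ would give $w\ge6+4+2$. So $D_1\le4$.

Let $E$ be the dual of the space of real polynomials of degree at most $4$, and let $\mathrm{ev}_t\in E$ be evaluation at $t$. There is a unique quintic form $P$ on $E$ whose polarization takes the value $Q(t)$ at $(\mathrm{ev}_{t_1},\dots,\mathrm{ev}_{t_5})$. It is translation invariant, and isobaric of weight $10=5\cdot4/2$. It is thus a highest weight vector of weight zero for $\mathrm{SL}_2$, that is, an invariant of binary quartics. The ring of these invariants is generated by two forms $I$ and $J$, of degrees $2$ and $3$. Hence $P$ is a nonzero multiple of $IJ$.

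Choose polynomials $p_1,p_2,p_3$ of degree one, with distinct real roots and sum zero. Put $l_1=p_2p_3$, $l_2=p_1p_3$ and $l_3=p_1p_2$. These form a basis of the polynomials of degree at most $2$, and $l_1l_2+l_1l_3+l_2l_3=0$. So $\phi\in E$ has as coordinates the entries of
\[
M=(\phi(l_il_j))=\begin{pmatrix}a_1&y_3&y_2\\y_3&a_2&y_1\\y_2&y_1&a_3\end{pmatrix},\qquad y_1+y_2+y_3=0.
\]
Evaluation at the root of $p_i$ is a positive multiple of the coordinate vector of $a_i$. Let $C$ be the matrix of the quadratic relation among the $l_i$, with $0$ on the diagonal and $1$ elsewhere. Up to scalars,
\begin{align*}
I&=\tfrac12\tr\big((CM)^2\big)=\sum_{i<j}a_ia_j+2\sum_ia_iy_i,\\
J&=\det M=a_1a_2a_3-\sum_ia_iy_i^2+2y_1y_2y_3.
\end{align*}
Since $Q\ge0$, we have $P\ge0$ when $y=0$ and all $a_i>0$. So $P$ is a positive multiple of $IJ$. By \eqref{eq:hodge}, the quadratic form
\[
\partial_{a_1}\partial_{a_2}\partial_{a_3}(IJ)=4\sum_{i<j}a_ia_j+4\sum_ia_iy_i-\sum_iy_i^2
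\]
has at most one positive eigenvalue. But on the plane $a=(u+v,u-v,u)$, $y=(2v,-2v,0)$, it equals $12u^2+4v^2$. This is a contradiction.
\end{proof}

\subsection{Further discussions and examples}

\begin{example}\label{ex:tori}
Let $E$ be an elliptic curve, and let $f$ act on $E^d$ by a unipotent integral matrix of Jordan type $\lambda$. Then $\plov(f)=\sum_j\lambda_j^2$ in every characteristic \cite{LOZ,Hu}. Over $\bC$, Lemma~\ref{lem:linear} shows that $\lambda$ is the partition of Theorem~\ref{thm:growth}. The partition $(d-1,1)$ attains the bound in Theorem~\ref{thm:gap}(1), and the seven partitions of $5$ give the seven values in Theorem~\ref{thm:gap}(2).
\end{example}

\begin{remark}
The proof also describes the extremal case of the bound $\plov(f)\le d^2$. In the setting of Theorem~\ref{thm:growth}, equality means that $G_z$ is generically a single Jordan block. The image of $G_z-1$ is vertical, so $\dim Z\le1$. Moreover, $U$ acts on $\Lie\cA_z$ by a single Jordan block. The nonzero quotients $(U-1)^j\cA_z/(U-1)^{j+1}\cA_z$ are then mutually isogenous elliptic curves. Hence $\cA_z$ is isogenous to a power of an elliptic curve.
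\end{remark}

Theorem~\ref{thm:growth} covers many automorphisms of uniruled varieties, for instance those induced on finite quotients by zero entropy automorphisms of abelian varieties. It does not cover all of them: the map $x\mapsto x+1$ of $\bP^1$ is not integrable, although it satisfies the growth formula. The proof needs the finite volume in Lemma~\ref{lem:finite}, and again to reach a Calabi--Yau pair. Without such a pair Lemma~\ref{lem:sections} fails, as the anticanonical class of the plane blown up at nine very general points shows.

\begin{question}
Is $\Phi_f\asymp S_\lambda$ for some partition $\lambda$, for every zero entropy automorphism of a projective variety or a compact K\"ahler manifold?
\end{question}

\end{document}
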